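\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newenvironment{proof}[1][Proof]{\noindent{\textbf{#1}\ }}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{\textbf{How Large Must a Generalized Book Be\\ to Be $\boldsymbol{p}$-Good?}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $B_q^{(r)}=K_r+qK_1$, and let $q_0(p,r)$ be the least positive integer such that
\[
r(K_{p+1},B_q^{(r)})=p(q+r-1)+1
\]
for all $q\ge q_0(p,r)$. We prove that $\log q_0(p,r)$ has order $r\log r$ for
every fixed $p\ge4$, has order $r$ for $p=2$, and lies between these orders for
$p=3$. Our upper bound on $\log q_0(p,r)$ is polynomial in $p$.
\end{abstract}

Keywords: Ramsey numbers; $p$-good; generalized books; blow-ups

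\section{Introduction}

In the terminology of Burr and Erd\H{o}s \cite{BE}, goodness of the generalized
book $B_q^{(r)}=K_r+qK_1$ with respect to $K_{p+1}$ is the statement
\begin{equation}\label{good}
r(K_{p+1},B_q^{(r)})=p(q+r-1)+1.
\end{equation}
Nikiforov and Rousseau \cite{NR} proved that for $p,r\ge2$ there is a least
positive integer $q_0(p,r)$ such that (\ref{good}) holds for all $q\ge q_0(p,r)$.
Their proof gives a tower-type bound, and they asked for the true rate of growth.
Fox, He and Wigderson \cite{FHW} showed that $q_0(p,r)\le 2^{r^{10(p+1)}}$, which
appears to be the best bound to date (see \cite{HLN}). For fixed $p$, the lower
bounds known to us are polynomial in $r$. We prove the following.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $p,r\ge2$:

\emph{(i)} $q_0(p,r)\le r^{Cp^{21}r}$ and $q_0(2,r)\le 2^{Cr}$;

\emph{(ii)} if $r\ge C$, then $q_0(p,r)\ge2^{cr}$; if also $p\ge4$, then
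$q_0(p,r)\ge r^{cr}$;

\emph{(iii)} if $p\ge C$, then $q_0(p,r)\ge 2^{c\sqrt p}$.
\end{theorem}

Thus $q_0(2,r)=2^{\Theta(r)}$, and $q_0(p,r)=r^{\Theta(r)}$ for every fixed
$p\ge4$. For $p=3$ we fall short of the order of $\log q_0$ by a factor $\log r$.
Also, $\log q_0$ lies between two powers of $p$ when $r$ is fixed; we do not
determine the right power and have not optimized the exponent $21$.

Unless stated otherwise, $G$ is a graph with vertex set $V$ and order $n$, $\mu$
is the uniform probability measure on $V$, and $N(u)$ is the neighborhood of $u$.
We write $\nu|_A$ for the measure $\nu$ conditioned on $A$. As in \cite{NR},
$K_p(r)$ is the complete $p$-partite graph with parts of size $r$, and
$bs^{(r)}(G)$ is the largest $q$ with $B_q^{(r)}\subset G$. A \emph{non-neighbor}
of a set $I$ is a vertex with no neighbor in $I$. The members of an independent set
are among its non-neighbors, so $bs^{(r)}(\overline G)+r$ is the largest number of
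non-neighbors of an independent $r$-set. Logarithms are natural. We put
$C_0=10^4$, and $C_1,C_2,\dots$ are absolute constants, each large enough in terms
of the preceding ones.

\section{The structure of graphs with many cliques}

Nikiforov \cite{Ni} proved that a graph with $\delta n^p$ copies of $K_p$ contains
$K_p(r)$ with $r=\Omega_p(\delta^p\log n)$. Random graphs show that one cannot
exceed $O_p(\log n/\log(1/\delta))$. Gir\~ao, Hunter and Wigderson \cite{GHW}
attained this order for blow-ups of triangle-free graphs and conjectured it for
all graphs; see \cite{FWZ} for later work. We need a weighted form (Lemma
\ref{blow}) of the following theorem, which gives this order for cliques when $n$
is large.

\begin{theorem}\label{nik}
For every $p\ge2$ there is $c_p>0$ with the following property. If
$0<\delta\le1/2$, $\log n\ge c_p^{-1}\log^2(1/\delta)$, and $G$ has at least
$\delta n^p$ copies of $K_p$, then $K_p(r)\subset G$ for
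$r=\lfloor c_p\log n/\log(1/\delta)\rfloor$.
\end{theorem}

Let $p\ge2$ and $S\ge8$ be integers, and put
\[
\gamma=1/S,\qquad s=1/(1-\gamma),
\]
so that $s$ and $S$ are conjugate exponents. All probability spaces are finite,
and products carry the product measure. Note that
\begin{equation}\label{interp}
\|f\|_s\le B^{\gamma}(\E f)^{1-\gamma}\qquad\text{if }0\le f\le B .
\end{equation}
For a function $T\ge0$ on $\Omega\times\Omega'$ put $Tf(u)=\E_vT(u,v)f(v)$, and
call $T$ a \emph{kernel} if $T1=1$. Its \emph{norm} $\|T\|$ is the maximum of
$\E\,T(u,v)h(u)f(v)$ over $\|h\|_s,\|f\|_s\le1$; thus
$\|Tf\|_S\le\|T\|\,\|f\|_s$. A kernel is \emph{regular} if its norm is at most $1$
and its transpose is also a kernel. For kernels $P,T$ with the same second space,
write
\[
\langle P,T\rangle(u,u')=\E_vP(u,v)T(u',v).
\]

Our first lemma is the decoupling and positivity argument of Kelley and Meka
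\cite{KM}, in the graph form used in \cite{AFKLM}. Lemmas \ref{star} and
\ref{count} are close to the counting lemma of Filmus, Hatami, Hosseini and Kelman
\cite{FHHK}. We give proofs because we need an error linear in $t/S$.

\begin{lemma}\label{km}
Let $P,T$ be kernels with the same second space, and let $t\ge2$ be even.

\emph{(i)} $\|\langle P,T\rangle-1\|_t^2\le
\|\langle P,P\rangle-1\|_t\,\|\langle T,T\rangle-1\|_t$.

\emph{(ii)} If $\|\langle T,T\rangle\|_S\le e^x$ and $t/S\le x\le1/2$, then
$\|\langle T,T\rangle-1\|_t\le6x$.
\end{lemma}

\begin{proof}
Put $\psi_P(v_1,\dots,v_m)=\E_u\prod_i(P(u,v_i)-1)$. Then
$\E(\langle P,T\rangle-1)^m=\E\,\psi_P\psi_T$, and (i) follows from the
Cauchy--Schwarz inequality. The same identity shows that all moments of
$\Delta=\langle T,T\rangle-1$ are nonnegative. Let $m$ be the least even integer
with $m\ge xS$, so that $t\le m\le2xS\le S$. Then
\[
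(S/m)^m\,\E\Delta^m\le\binom Sm\E\Delta^m\le\E(1+\Delta)^S\le e^m,
\]
whence $\|\Delta\|_t\le\|\Delta\|_m\le em/S\le6x$.
\end{proof}

\begin{lemma}\label{star}
Let $t\ge2$ be even and $\theta\ge t/S$. For $a\in[m]$, let $T_a$ be a kernel on
$\Omega_a\times\Omega_0$ with $T_a\le e^t$ and $\|T_a\|\le e^\theta$. Put
$F_m(u_1,\dots,u_m)=\E_v\prod_aT_a(u_a,v)$. Then $\|F_m\|_S\le e^{m^2\theta}$.
If $C_0m^2\theta\le1/8$, then $|\log F_m|\le C_0m^2\theta$ outside a set of
measure at most $me^{-t}$.
\end{lemma}

\begin{proof}
Both assertions are proved by induction, starting from $F_1=1$. Applying
(\ref{interp}) to $\prod_{a<m}T_a(u_a,\cdot)$, we get
\[
\E_{u_m}F_m^S\le e^{\theta S}e^{(m-1)t}F_{m-1}^{S-1}\le e^{m\theta S}F_{m-1}^{S-1}.
\]
This gives the first assertion, since $m+(m-1)^2\le m^2$.

Suppose the second holds for $m$, and $C_0(m+1)^2\theta\le1/8$. Let $U$ be the set
of $u=(u_1,\dots,u_m)$ with $|\log F_m(u)|\le C_0m^2\theta$. Define a kernel by
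$P(u,v)=\prod_{a\le m}T_a(u_a,v)/F_m(u)$ for $u\in U$, and $P(u,v)=1$ otherwise.
The first assertion, applied to two copies of the list $T_1,\dots,T_m$, gives
\[
\E\langle P,P\rangle^S\le1+e^{(2C_0+4)m^2\theta S}\le e^{3C_0m^2\theta S}.
\]
It also gives $\|\langle T_{m+1},T_{m+1}\rangle\|_S\le e^{4\theta}$. By Lemma
\ref{km}, $\|\langle P,T_{m+1}\rangle-1\|_t\le21\sqrt{C_0}\,m\theta$. Hence, by
Markov's inequality, $|\langle P,T_{m+1}\rangle-1|\le C_0m\theta$ outside a set of
measure at most $e^{-t}$. For $u\in U$ we have
$F_{m+1}=F_m\langle P,T_{m+1}\rangle$, so
$|\log F_{m+1}|\le C_0(m^2+2m)\theta$ outside the two exceptional sets.
\end{proof}

In the next two lemmas $T_{ab}$ $(1\le a<b\le j)$ is a kernel on
$\Omega_a\times\Omega_b$, evaluated at $(u_a,u_b)$ and bounded by a number
$M\ge100p^2$. Put $\theta_0=1/(8C_0p^3)$.

\begin{lemma}\label{count}
Suppose $2\le j\le p$, $S\ge C_1p^5\log M$, and $\|T_{ab}\|\le e^{\theta_0}$ for
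all $a<b$. Then every $h:\Omega_1\times\Omega_2\to[0,1]$ satisfies
\[
\Big|\E\,h\prod T_{ab}-\E\,hT_{12}\Big|\le\tfrac14\,\E\,hT_{12}+2/M .
\]
In particular, $2/3\le\E\prod T_{ab}\le4/3$.
\end{lemma}

\begin{proof}
Take an even $t$ between $p^2\log M$ and $2p^2\log M$, and put
$\Sigma_i=\E\,h\prod_{a<b\le i}T_{ab}$. For $i\ge3$, we obtain $\Sigma_i$ by
multiplying the integrand of $\Sigma_{i-1}$ by $F=\E_{u_i}\prod_{a<i}T_{ai}$. By
Lemma \ref{star}, $|\log F|\le1/(8p)$ outside a set of measure at most
$pM^{-p^2}$. Both integrands are at most $M^{p^2/2}$, so this set contributes at
most $1/(pM)$ to either expectation. Therefore
\[
e^{-1/(8p)}\Sigma_{i-1}-1/(pM)\le\Sigma_i\le e^{1/(8p)}\Sigma_{i-1}+1/(pM),
\]
and the lemma follows by iteration.
\end{proof}

\begin{lemma}\label{restrict}
Suppose $1\le j\le p$, $S\ge C_2(p^5\log M+p^4/\varepsilon)$, and all $T_{ab}$ are
regular. If each $X_a\subset\Omega_a$ has measure at least $\varepsilon>0$, then
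\[
\E\prod T_{ab}\prod1_{X_a}\ge\tfrac12(\varepsilon/2)^j .
\]
\end{lemma}

\begin{proof}
We may assume $j\ge2$. Let $T$ be regular, and let $h,f$ have mean $0$ and
variance $1$. Testing $\|T\|\le1$ on $1+xh$ and $1+xf$ as $x\to0$ gives
$\E\,Thf\le s-1\le2\gamma$. Thus $\|Tf-\E f\|_2\le2\gamma\|f\|_2$ for every $f$.
Put $\eta=\theta_0/4$. If $Y$ has measure $y\ge\varepsilon/2$, then Chebyshev's
inequality gives
\[
\mathbb P\big(T1_Y<(1-\eta)y\big)\le\frac{4\gamma^2}{\eta^2y}\le\frac{\varepsilon}{2p}.
\]
So we can choose $Y_j,\dots,Y_1$ in turn, with $Y_a\subset X_a$ of measure
$y_a\ge\varepsilon/2$, such that $T_{ab}1_{Y_b}\ge(1-\eta)y_b$ on $Y_a$ for all
$b>a$. Give each $Y_a$ the conditional measure. Then
\[
\widetilde T_{ab}(u,v)=\frac{y_b\,T_{ab}(u,v)}{T_{ab}1_{Y_b}(u)}
\le\frac{T_{ab}(u,v)}{1-\eta}
\]
is a kernel on $Y_a\times Y_b$. It is bounded by $2M$, and its norm is at most
$(1-\eta)^{-1}(y_ay_b)^{-\gamma}\le e^{\theta_0}$. By Lemma \ref{count}, the
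expectation in question is at least $\frac23(1-\eta)^{p^2}\prod y_a$.
\end{proof}

We now extract regular kernels from a family of cliques. For $f\ge0$ on $V^I$
define
\[
\Phi(f)=\max\Big\{\E_\mu\,f(u)\prod_{a\in I}g_a(u_a):\ g_a\ge0,\ \|g_a\|_s\le1\Big\},
\]
and identify sets with their indicators. Thus $\Phi(U)=\mu(U)^\gamma$ for
$U\subset V$. Let $\Phi_j(U)$ be the value of $\Phi$ on the set of ordered
$j$-cliques in $U$. Maximizing density with a small penalty for shrinking is a
familiar way to find one regular pair (compare \cite{PRR}). Here we maximize over
cliques and take marginals, which makes all pairs regular at once.

\begin{lemma}\label{reg}
Let $1\le j\le p$, $0<\tau\le1/(100p^2)$, $M=e^{2L}/\tau$ and
$S\ge C_1p^5\log M$. Suppose $\K\subset V^j$ and $\Phi(\K)\ge e^{-L}$. Then there
are probability measures $\nu_a=\rho_a\mu$ with supports $\Omega_a$, regular
kernels $T_{ab}$ on $(\Omega_a,\nu_a)\times(\Omega_b,\nu_b)$, and functions
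$0\le T'_{ab}\le T_{ab}$ such that:

\emph{(i)} $\rho_a\le e^{2SL}$, $T_{ab}\le M$, and both are supported on the
corresponding projections of $\K$;

\emph{(ii)} if $J\subset[j]$ and $|J|\ge j-1$, then, with all indices running over
$J$,
\[
\E_\nu\Big(\prod T_{ab}-\prod T'_{ab}\Big)\le5p^2\tau,\qquad
\prod T'_{ab}\prod\rho_a^\gamma\le e^{(1+1/p)L}\tau^{-7p^5}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=1/(2p^3)$. Below, $I$ ranges over the subsets of $[j]$ with one or two
elements, of which there are at most $p^2$, and $\F_I$ is the projection of $\F$
to $V^I$. Choose a nonempty $\F\subset\K$ maximizing
$\Phi(\F)\prod_I\Phi(\F_I)^{-\kappa}$, and put $Z=\Phi(\F)$. Since
$Z\le\Phi(\F_I)\le1$, comparison with $\K$ gives $Z^{1-1/(2p)}\ge e^{-L}$, so
\[
Z\ge e^{-(1+1/p)L}.
\]
Let $g_1,\dots,g_j$ attain $\Phi(\F)$, and let $Q$ be the probability measure on
$V^j$ with density $Z^{-1}1_\F\prod g_a$. For $H\subset\F_I$, compare $\F$ with
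$\{u\in\F:u_I\in H\}$, on which $\Phi$ is at least $Z\,Q(u_I\in H)$. This yields
\begin{equation}\label{max}
Q(u_I\in H)\le\big(\Phi(H)/\Phi(\F_I)\big)^\kappa .
\end{equation}

Define $D_I(u_I)=Z^{-1}\E_\mu\big(1_\F\prod_{a\notin I}g_a\mid u_I\big)$. Then
$D_I\le1/Z$, $D_I$ vanishes outside $\F_I$, $\Phi(D_I)\le1$, and the marginal of
$Q$ on $V^I$ has density $D_I\prod_{a\in I}g_a$. As
$\|D_a\|_S\le1=\E D_ag_a$, the equality case of H\"older's inequality gives
$D_a=g_a^{s-1}$. So the marginal $\nu_a$ of $Q$ has density $\rho_a=g_a^s$, and
$\rho_a^\gamma=D_a\le1/Z$. For $u\in\F_a$, inequality (\ref{max}) with
$H=\F_a\setminus\{u\}$ gives
\[
1-\nu_a(u)\le(1-1/|\F_a|)^{\gamma\kappa}\le1-\gamma\kappa/n .
\]
Hence $\Omega_a=\F_a$, and on this set $\rho_a\ge\gamma\kappa\ge\gamma^2$ and
$D_a\ge\gamma^{2\gamma}\ge1/2$.

Let $T_{ab}=D_{ab}/(D_aD_b)\le4/Z$. This is the density of the marginal of $Q$
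with respect to $\nu_a\times\nu_b$. It is regular, because for $h,f\ge0$,
\[
\E_\nu\,T_{ab}hf=\E_\mu\,D_{ab}(g_ah)(g_bf)\le\|h\|_{L^s(\nu_a)}\|f\|_{L^s(\nu_b)}.
\]
This proves (i).

Put $x_I=\Phi(\F_I)D_I$. Then
$Q(x_I<\tau)\le\tau\Phi(\F_I)^{-1}\E_\mu1_{\F_I}\prod_{a\in I}g_a\le\tau$. The set
$H=\{x_I>\tau^{-1/\kappa}\}$ has $\Phi(H)\le\tau^{1/\kappa}\Phi(\F_I)$, so
$Q(u_I\in H)\le\tau$ by (\ref{max}). Let $T'_{ab}=T_{ab}$ where $x_a$, $x_b$ and
$x_{ab}$ all lie in $[\tau,\tau^{-1/\kappa}]$, and $T'_{ab}=0$ elsewhere. Then
$\E_\nu(T_{ab}-T'_{ab})\le6\tau$. Applying Lemma \ref{count} with each pair in
turn placed first gives the first inequality in (ii).

The second is clear if $|J|\le1$, so let $|J|\ge2$. With indices in $J$, put
\[
\Lambda=\prod T_{ab}\prod\rho_a^\gamma=\prod D_{ab}\prod D_a^{2-|J|}.
\]
Call a tuple \emph{typical} if $x_I\in[\tau,\tau^{-1/\kappa}]$ for all
$I\subset J$. On typical tuples $\Lambda$ varies by a factor of at most
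$\tau^{-(1+1/\kappa)3p^2/2}\le\tau^{-6p^5}$, and they have $Q$-measure at least
$1/2$. By Lemma \ref{count},
\[
\E_Q\Lambda=Z^{-1}\,\E_\nu\,1_\F\prod_{a\notin J}D_a^{-1}
\prod_{a,b\in J}T_{ab}\le3/Z .
\]
So $\Lambda\le6/Z$ at some typical tuple, and $\Lambda\le6\tau^{-6p^5}/Z$ at all of
them. Since $\prod T'_{ab}$ vanishes at other tuples, (ii) follows.
\end{proof}

Suppose that $\K$ consists of cliques and $h_a\ge0$ on $\Omega_a$. Then
$\|h_a\rho_a^{1-\gamma}\|_{L^s(\mu)}=\|h_a\|_{L^s(\nu_a)}$, and (ii) gives, with
indices in $J$,
\begin{equation}\label{transfer}
\E_\mu\,1_{\rm clique}\prod h_a\rho_a^{1-\gamma}
\ \ge\ e^{-(1+1/p)L}\,\tau^{7p^5}\;\E_\nu\prod T'_{ab}\prod h_a .
\end{equation}
As in \cite{GHW}, we build a blow-up by choosing one part at a time at random.

\begin{lemma}\label{blow}
Let $r\ge1$, $L\ge C_3p^6\log p$, $S\ge C_3p^5(L+r)$ and $\log n\ge20SL$. If
$\Phi_p(V)\ge e^{-L}$, then $K_p(r)\subset G$.
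\end{lemma}

\begin{proof}
Put $L_p=L$ and $L_{j-1}=(1+1/p)L_j+L/p$, so that $L_j\le6L$ for $j\in[p]$.
Suppose $j\ge2$ and $\Phi_j(U)\ge e^{-L_j}$. We shall find $r$ distinct vertices of
$U$ whose common neighborhood $U'$ in $U$ has $\Phi_{j-1}(U')\ge e^{-L_{j-1}}$.
This suffices, for after $p-1$ steps at least $ne^{-6SL}\ge r$ vertices remain.

Apply Lemma \ref{reg} to the ordered $j$-cliques of $U$, with $L_j$ in place of $L$
and $\tau=1/(100p^2)$. The kernels are bounded by $M=e^{13L}$. Put
\[
\Pi=\prod_{a<b<j}T'_{ab},\qquad F=\E_v\prod_{a<j}T_{aj}(u_a,v),\qquad
\xi=\frac L{10p}.
\]
Then $\Pi\le M^{p^2/2}$, and $\E\Pi\ge3/5$ by Lemmas \ref{count} and \ref{reg}.
Use Lemma \ref{star} with an even $t\in[13p^2L,14p^2L]$ and $\theta=t/S$. Since
$C_0p^2\theta r\le\xi$ and $r\le S$, we obtain
\[
\E\,\Pi F^r\ge\tfrac12e^{-\xi},\qquad \E F^r\le e^{\xi/2}.
\]
Choose $v_1,\dots,v_r$ independently from $\nu_j$, and put
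$h_a(u)=\prod_iT_{aj}(u,v_i)$ for $a<j$. Each $h_a$ is supported on their common
neighborhood $U'$. The mean of $\E_\nu\,\Pi\prod h_a$ is $\E\,\Pi F^r$, and choices
with a repeated vertex contribute at most
$r^2e^{12SL}M^{p^2+pr}/n\le\frac14e^{-\xi}$ to it. The mean of $\prod\E h_a$ is
$\E F^r$. So by (\ref{interp}) and Jensen's inequality, the mean of
$\prod\|h_a\|_s$ is at most $M^{pr\gamma}e^{\xi/2}\le e^\xi$. Hence some choice of
distinct vertices satisfies
\[
\E_\nu\,\Pi\prod h_a\ge\tfrac14e^{-2\xi}\prod\|h_a\|_s>0 .
\]
By (\ref{transfer}),
$\Phi_{j-1}(U')\ge\frac14e^{-2\xi}e^{-(1+1/p)L_j}\tau^{7p^5}\ge e^{-L_{j-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nik}]
We have $\Phi_p(V)\ge\delta$ for every $S$. Apply Lemma \ref{blow} with
$L=2C_3p^7\log(1/\delta)$ and $S=\lceil C_3p^5(L+r)\rceil$. If $c_p$ is small
enough, then $20SL\le\log n$.
\end{proof}

\section{Books in the complements of $\boldsymbol{K_{p+1}}$-free graphs}

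This section is devoted to the following theorem.

\begin{theorem}\label{book}
There is an absolute constant $C$ such that, for $p,r\ge2$, every $K_{p+1}$-free
graph $G$ of order $n\ge r^{Cp^{21}r}$ satisfies
\[
bs^{(r)}(\overline G)\ge n/p-r .
\]
If $p=2$, it is enough that $n\ge2^{Cr}$.
\end{theorem}

Throughout the section we assume that $G$ is $K_{p+1}$-free and, for a
contradiction, that
\begin{equation}\label{few}
\text{every independent $r$-set has fewer than $n/p$ non-neighbors.}
\end{equation}
As in \cite{NR} and \cite{FHW}, it is enough to find a copy of $K_p(r)$. Indeed,
its parts are independent and every vertex is a non-neighbor of some part, since
otherwise $K_{p+1}\subset G$. This contradicts (\ref{few}).

The next lemma is a weighted version of an observation from \cite{FHW}. Put
$\varepsilon=1/(4pr)$.

\begin{lemma}\label{expand}
If $\nu$ is a probability measure on $V$ with $\nu(u)\le2^{-p-r-1}$ for all $u$,
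then $\mu\{w:\nu(N(w))<\varepsilon\}<2/(2p-1)$.
\end{lemma}

\begin{proof}
Start with the weights $\nu(u)$. While the total weight is at least $1/2$, its
support has at least $2^{p+r}\ge r(K_{p+1},K_r)$ vertices, and so contains an
independent $r$-set $I$. Subtract the least weight $x_I$ on $I$ from every vertex
of $I$, and repeat. At the end $r\sum x_I>1/2$. If $I$ is chosen with probability
proportional to $x_I$, then $\mathbb P(u\in I)\le2r\nu(u)$. A vertex $w$ with
$\nu(N(w))<\varepsilon$ is therefore a non-neighbor of $I$ with probability at
least $1-1/(2p)$. Now apply (\ref{few}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{book}, general case]
In outline, if $\Phi_j(V)$ is not too small and $j<p$, then Lemma \ref{reg} gives
$j$ measures joined by regular kernels. By Lemma \ref{expand}, many vertices have a
sizeable neighborhood in all $j$ measures. By Lemma \ref{restrict}, each of them
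extends many $j$-cliques. So $\Phi_{j+1}(V)$ is not too small either, and at $j=p$
Lemma \ref{blow} applies.

For the details, put
\[
\tau=\frac{(\varepsilon/2)^p}{100p^2},\qquad L=C_4p^7\log(pr),\qquad
S=\lceil C_4^2p^{13}r\rceil .
\]
Since $\log(pr)\le p\log r$, we have $\log n\ge20SL$ if $C$ is large. Let $L_1=0$
and $L_{j+1}=(1+1/p)L_j+L/(3p)$, so that $L_j\le L$ for $j\le p$. We claim that
$\Phi_j(V)\ge e^{-L_j}$ for $j\le p$. This is clear for $j=1$.

Assume it for some $j<p$, and apply Lemma \ref{reg} to the ordered $j$-cliques of
$G$. The kernels are bounded by $e^{3L}$, and
$\nu_a(u)\le e^{2SL}/n\le2^{-p-r-1}$. By Lemma \ref{expand}, the set $W$ of
vertices $w$ with $\nu_a(N(w))\ge\varepsilon$ for all $a\in[j]$ has
$\mu(W)\ge1/(2p)$. For $w\in W$, Lemmas \ref{restrict} and \ref{reg} give
\[
\E_\nu\prod T'_{ab}\prod1_{N(w)}(u_a)\ge\tfrac12(\varepsilon/2)^p-5p^2\tau\ge\tau .
\]
Take $g_a=\rho_a^{1-\gamma}$ for $a\le j$ and $g_{j+1}=1$ in the definition of
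$\Phi_{j+1}(V)$. Using (\ref{transfer}) with $h_a=1_{N(w)}$ for each $w\in W$, we get
\[
\Phi_{j+1}(V)\ge\frac{\tau}{2p}\,e^{-(1+1/p)L_j}\tau^{7p^5}\ge e^{-L_{j+1}},
\]
because $\log(1/\tau)=O(p\log(pr))$. The claim follows, and Lemma \ref{blow} gives
$K_p(r)\subset G$.
\end{proof}

For triangles we save the factor $\log r$ by first passing to a pair of measures
of constant edge density.

\bigskip
\begin{proof}[Proof of Theorem \ref{book} for $p=2$]
By the general case we may assume that $r$ is large. Call two probability measures
on $V$ an \emph{$L$-pair} if their densities with respect to $\mu$ are at most
$e^{r/L}$ and their \emph{edge density}, the probability that independent samples
from them are adjacent, is at least $e^{-L}$. By Lemma \ref{expand}, $(\mu,\mu)$ is
a $(2\log r)$-pair.

\medskip
\noindent\textit{Claim.} Let $L_0$ be a large absolute constant, and let
$L_0\le L\le2\log r$. If there is an $L$-pair, then there are two measures with
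densities at most $e^{O(r/L)}$ and edge density $\Omega(L^{-4})$. The implied
constants are absolute and do not depend on $L_0$.
\medskip

For a suitable constant $C_5$ and $L_0$ large, the new measures form an
$(L/C_5)$-pair. Iterating, we reach an $L$-pair with $1\le L\le L_0$. If $\rho$ and
$\rho'$ are its densities, the test functions $\rho^{1-\gamma}$ and
$(\rho')^{1-\gamma}$ show that $\Phi_2(V)\ge e^{-L_0-2}$ for all $S\ge r$. Lemma
\ref{blow}, with $S=O(r)$, then gives $K_2(r)\subset G$ for $n\ge2^{Cr}$. It remains
to prove the claim.

Put $S=\lceil r/L^2\rceil$. By the Cauchy--Schwarz inequality, the $4$-cycles have
density at least $e^{-4L}$ in the given pair. So there are vertices $x,y$ such
that the set $\K$ of edges in $N(x)\times N(y)$ has probability at least $e^{-4L}$.
The same test functions give $\Phi(\K)\ge e^{-4L-2\gamma r/L}\ge e^{-6L}$. Lemma
\ref{reg}, with $\tau=1/400$, yields measures $\nu_1,\nu_2$ with densities at most
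$e^{24r/L}$ and a regular kernel $T\le e^{13L}$ supported on edges. The supports
$\Omega_1\subset N(x)$ and $\Omega_2\subset N(y)$ are independent sets.

Write $a_w=\nu_1(N(w))$ and $b_w=\nu_2(N(w))$. With probability at least
$1-e^{-r}$, $r$ independent samples from either measure are distinct. So by
(\ref{few}), the function
\[
\phi(w)=(1-a_w)^r+(1-b_w)^r-1
\]
has $\E_\mu\phi\le2e^{-r}$. Let $m_w=\max(a_w,b_w)$. Call $w$ \emph{ordinary} if
$m_w\le1/(4r)$, or if $m_w\le L^{-3}$ and $\min(a_w,b_w)\le e^{-2rm_w}/(2r)$.
Ordinary vertices have $\phi(w)\ge\sigma:=\frac12e^{-2r/L^3}$, and always
$\phi\ge-1$. Hence the other vertices have measure at least $\sigma/4$. By symmetry
and the pigeonhole principle, there are $a\ge1/(4r)$ and a set $W$ of non-ordinary
vertices with $\mu(W)\ge e^{-r/L}$ such that $b_w\le a_w$ and $a<a_w\le2a$ on $W$.
If $a>L^{-3}/2$, then $(\nu_1,\mu|_W)$ proves the claim. So assume
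$a\le L^{-3}/2$. Then
\[
b_w\ge b:=e^{-4ra}/(2r)\qquad(w\in W).
\]

\textit{Case 1: $\max(L^2,ra)\ge\log r$.} Let $t$ be the least even integer with
$t\ge\log(1/b)+13L$. Then $t=O(ra+\log r)$, so $t=O(L^2ra)$ and $t\gamma=O(1/L)$.
Give $W$ the uniform measure, let $P(w,u)=1_{N(w)}(u)/a_w$ on $W\times\Omega_1$,
and let $T^*$ be the transpose of $T$. As $G$ has no triangle,
$\langle P,T^*\rangle(w,v)=0$ whenever $v\in N(w)$. This event has probability at
least $e^{-t}$, so $\|\langle P,T^*\rangle-1\|_t\ge1/e$. Lemmas \ref{star} and
\ref{km}(ii) give $\|\langle T^*,T^*\rangle-1\|_t\le24t\gamma$. By Lemma
\ref{km}(i),
\[
\|\langle P,P\rangle-1\|_t\ge R:=1/(180t\gamma)\ge4 .
\]
Thus $\|\langle P,P\rangle\|_t\ge3R/4$. Since $\langle P,P\rangle\le1/a$, we have
$\langle P,P\rangle\ge R/4$ with probability at least $a^t$. So there are $w'\in W$
and $W'\subset W$ with $|W'|\ge a^t|W|$ and $\langle P,P\rangle(w,w')\ge R/4$ for
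all $w\in W'$. The pair $(\nu_1|_{N(w')},\mu|_{W'})$ has edge density at least
$aR/4=\Omega(L^{-4})$. Its densities are at most $e^{O(r/L)}$, because
$t\log(1/a)=O(ra\log(1/a)+\log^2r)=O(r/L)$.

\textit{Case 2: $\max(L^2,ra)<\log r$.} Now $b\ge r^{-6}$. We use a fingerprint
argument in the style of Kleitman and Winston \cite{KW}. For $w\in W$ put
\[
Y=N(w)\cap\Omega_2,\qquad X=\{u\in\Omega_1:T1_Y(u)\le b_w/2\},\qquad z=\nu_1(X).
\]
We first show that $z=O(L^3a)$. This is clear if $z\le b_w$. Otherwise let
$\lambda=\log(2z/b_w)$, $h=1-1_X$ and $f=1+(z/b_w)1_Y$. Then $\E\,Thf\ge1-z^2/2$
and $\|h\|_s\le1-z+\gamma z$. Since $2\gamma\lambda\le1$,
\[
\|f\|_s\le\E f^s\le1-b_w+(b_w+z)e^{2\gamma\lambda}\le1+z+8\gamma\lambda z .
\]
Regularity of $T$ gives $z^2/2\le2\gamma z+8\gamma\lambda z$, so
$z/\gamma\le22\lambda$. But $\lambda\le\log(z/\gamma)+\log(4L^2)+4ra$. Therefore
$z=O(\gamma(\log L+ra))=O(L^3a)$.

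Choose $w\in W$ uniformly, and then $v_1,\dots,v_m$ independently from $\nu_2|_Y$,
where $m=\lceil2e^{13L}\log r\rceil$. Let $A$ be the set of non-neighbors of
$\{v_1,\dots,v_m\}$ in $\Omega_1$. A vertex of $\Omega_1\setminus X$ is adjacent to
each $v_i$ with probability at least $e^{-13L}/2$. Hence
$\E\,\nu_1(A)\le O(L^3a)+1/r$, and $\nu_1(A)=O(L^3a)$ with probability at least
$1/2$. Each outcome has probability at most $|W|^{-1}b^{-m}\prod\nu_2(v_i)$. So
some $v_1,\dots,v_m$ with $\nu_1(A)=O(L^3a)$ have a set $W'$ of at least
$b^m|W|/2$ common neighbors in $W$. As $G$ has no triangle,
$N(w)\cap\Omega_1\subset A$ for all $w\in W'$. Thus $\nu_1(A)\ge a$, and
$(\nu_1|_A,\mu|_{W'})$ has edge density $\Omega(L^{-3})$. Finally,
$m\log(1/b)=r^{o(1)}\le r/L$, and the claim is proved.
\end{proof}

\section{The growth of $\boldsymbol{q_0(p,r)}$}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The graph $K_p(q+r-1)$ shows that the left side of (\ref{good}) is at least the
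right side. Conversely, let $G$ be $K_{p+1}$-free of order $n=p(q+r-1)+1$, with $q$
at least the stated bound. Theorem \ref{book} gives
$bs^{(r)}(\overline G)\ge q-1+1/p$, so $B_q^{(r)}\subset\overline G$.
\end{proof}

For the lower bounds, call a graph a \emph{$(p,m)$-example} if it is
$K_{p+1}$-free, has more than $pm$ vertices, and each of its independent $r$-sets
has at most $m$ non-neighbors. If $m\ge r$, such a graph shows that (\ref{good})
fails for $q=m-r+1$. Its join with an independent $m$-set is a $(p+1,m)$-example.
Theorem \ref{main}(ii) therefore follows from the next two theorems.

\begin{theorem}\label{low2}
For large $r$ there is a $(2,m)$-example with $m=2^{\Theta(r)}$.
\end{theorem}

\begin{proof}
Put $k=\lfloor r/4\rfloor$, $\ell=\lfloor2^{k/2-2}\rfloor$ and $m=2\ell-r+2k$. Let
$V_1$ be an independent set of $m-k$ vertices, and let $V_2$ span a perfect
matching with $\ell$ edges. Join each vertex of $V_1$ to exactly one end of each
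matching edge, chosen uniformly and independently. The graph has no triangle, and
its order $m-k+2\ell$ exceeds $2m$ because $r>3k$.

Two given $k$-sets, one in $V_1$ and one in $V_2$, have no edge between them with
probability at most $2^{-k^2}$. Since $(2\ell)^{2k}2^{-k^2}<1$, we may assume that
there is no such pair. Let $I$ be an independent $r$-set. If $|I\cap V_1|\ge k$,
then $I$ has fewer than $|V_1|+k=m$ non-neighbors. Otherwise $|I\cap V_2|>r-k$. In
that case $I$ has fewer than $k$ non-neighbors in $V_1$ and, because of the
matching, fewer than $2\ell-(r-k)$ in $V_2$. The total is again less than $m$.
\end{proof}

The second construction uses disjointness of random sets whose size is near the
square root of the ground set, a setting familiar from communication complexity
\cite{BFS}.

\begin{theorem}\label{low4}
For large $r$ there is a $(4,m)$-example with $m=r^{\Theta(r)}$.
\end{theorem}

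\begin{proof}
Put $\eta=1/100$ and
\[
k=\lfloor r/5\rfloor,\quad h=\lfloor\eta k/4\rfloor,\quad
x=\lfloor\tfrac12h\log h\rfloor,\quad \ell=\lfloor h^{\eta h/10}\rfloor .
\]
Take independent sets $V_1,\dots,V_5$ of size $\ell$, and call $V_1\cup V_2$ and
$V_3\cup V_4\cup V_5$ the two \emph{sides}. Give each vertex $u$, independently, a
uniform point $i_u\in[x]\times[h]$ and the graph $X_u\subset[x]\times[h]$ of a
uniform function $[x]\to[h]$. For $u,v$ in different classes:
\begin{itemize}
\item if they are on the same side, join them when $X_u\cap X_v=\varnothing$;
\item if they are on opposite sides, join them when $i_u\in X_v$ or $i_v\in X_u$.
\end{itemize}
A copy of $K_5$ would have one vertex in each class, and so six edges between the
sides. Direct each of these as $u\to v$ so that $i_v\in X_u$. Some vertex $w$
receives two of the six edges, from vertices $u,u'$ on the same side. Then
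$i_w\in X_u\cap X_{u'}$, so $u$ and $u'$ are not adjacent. Hence the graph is
$K_5$-free.

With probability tending to $1$, the following two statements hold.

(a) Any two sets $X_u,X_v$ share fewer than $\eta h$ points. Indeed, a given pair
fails with probability at most $(ex/(\eta h^2))^{\eta h}\le h^{-\eta h/2}$.

(b) The union of any $k$ sets $X_u$ misses at most $\eta xh$ points. Indeed, $X_u$
avoids a given set of more than $\eta xh$ points with probability at most
$e^{-\eta x}$, and $2^{xh}(5\ell)^ke^{-\eta xk}\le e^{-\eta xk/2}$.

Fix a $k$-set $I\subset V_a$, condition on data for its vertices satisfying (a) and
(b), and let $v\in V_b$ with $b\ne a$. We claim that $v$ is a non-neighbor of $I$
with probability at most $3\eta$. For opposite sides this follows from (b). For the
same side, $v$ is adjacent to each $u\in I$ with probability
$\pi=(1-1/h)^x\ge h^{-2/3}$. If the sets of two vertices of $I$ share $g<\eta h$
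points, then $v$ is adjacent to both with probability
\[
(1-1/h)^g(1-2/h)^{x-g}\le(1-1/h)^{-g}\pi^2\le e^{2\eta}\pi^2 .
\]
By Chebyshev's inequality, $v$ has no neighbor in $I$ with probability at most
$1/(k\pi)+e^{2\eta}-1\le3\eta$, as claimed.

These events are independent for different $v\in V_b$. By Hoeffding's inequality,
$I$ has more than $4\eta\ell$ non-neighbors in $V_b$ with probability at most
$e^{-2\eta^2\ell}$. There are at most $20\ell^k$ choices of $I$ and $b$, so with
positive probability this never happens. Every $r$-set has $k$ vertices in one
class, and so has at most $\ell+16\eta\ell$ non-neighbors. As the graph has $5\ell$
vertices, it is a $(4,m)$-example for $m=\lfloor6\ell/5\rfloor$.
\end{proof}

The last part of Theorem \ref{main} is the random graph calculation at the end of
\cite{NR}, with different parameters.

\bigskip
\begin{proof}[Proof of Theorem \ref{main}(iii)]
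Let $n=\lfloor e^{\sqrt p/4}\rfloor$, and make each pair of vertices a non-edge
independently with probability $\beta=(2p)^{-1/2}$. The expected number of copies
of $K_{p+1}$ is at most $(ne^{-\beta p/2})^{p+1}=o(1)$. A given pair has at most
$2+n/(2p)$ non-neighbors on average. By Chernoff's inequality, with probability
tending to $1$ every pair, and hence every $r$-set, has fewer than $n/p$
non-neighbors. This gives a $(p,m)$-example with $m=\lceil n/p\rceil-1$. If
$r\le m/2$, then $q_0(p,r)>m/2$. If $r>m/2$, part (ii) gives a larger bound.
\end{proof}

\end{document}
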